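\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\X}{\mathscr{X}}
\newcommand{\Y}{\mathscr{Y}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\D}{\mathscr{D}}
\renewcommand{\O}{\mathscr{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\HH}{H\!H}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\Pois}{\mathrm{Pois}}
\newcommand{\MC}{\mathrm{MC}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}

\title{Deformation quantization and formality for orbifolds}
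\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Kontsevich's classification of deformation quantizations to all quasi-projective complex orbifolds. The noncommutative deformations of an orbifold $\X$, including those along twisted sectors, are the twisted Poisson deformations of a canonical birational model of $\X$. We show further that a Gorenstein orbifold and each of its projective crepant resolutions have the same noncommutative deformations. This prediction of the derived McKay conjecture is obtained in every dimension and for arbitrary stabilizers. Finally, we prove that the Hochschild cochain algebra of a projective symplectic orbifold is formal, although by a theorem of Negron and Schedler the corresponding sheaf of algebras is not formal in general.
\end{abstract}

\maketitle

\section{Introduction}

We work over $\C$. An \emph{orbifold} is a smooth, connected, separated Deligne--Mumford stack of finite type with trivial generic stabilizer and quasi-projective coarse space. It is \emph{projective} if its coarse space is, and \emph{Gorenstein} if each stabilizer acts on the tangent space with determinant one.

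For a smooth variety, Kontsevich's formality theorem \cite{Kon,CVdB} replaces Hochschild cochains by polyvector fields, and so classifies noncommutative deformations by Poisson data. Negron and Schedler computed the local cup product for a quotient orbifold and showed that the multiplicative form of this theorem fails there \cite[\S 8]{NS}. They also raised the corresponding question for the Lie structure \cite[\S 1.3]{NS}. Two problems then present themselves. What takes the place of Kontsevich's classification for an orbifold? And can the global Hochschild complex be formal when the local one is not?

We solve the first problem for all orbifolds, and the second for projective symplectic orbifolds.

\subsection{The structure of the deformation space}

Let $C^\bullet(\X)$ be the Hochschild complex of the dg category $\Perf(\X)$. For a local Artin algebra $R$ we write $\Def(\X)(R)$ for the Maurer--Cartan space of the dg Lie algebra $C^\bullet(\X)[1]$ over $R$. This is the space of noncommutative deformations of $\X$; see \cite{LVdB} and \cite[Appendix A]{NS}. For an orbifold $\Y$ we similarly write $\Pois(\Y)$ for the Maurer--Cartan functor of $\RG(\Y,T^{poly}_\Y)[1]$, with the Schouten bracket. Its points are the \emph{twisted Poisson deformations} of $\Y$ (cf.\ \cite{Yek}), and its tangent space is
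\[
H^0(\Y,\wedge^2T_\Y)\oplus H^1(\Y,T_\Y)\oplus H^2(\Y,\O_\Y).
\]

Let $\X^\circ\subset\X$ be the open set of points whose stabilizer fixes a subspace of codimension at most three in the tangent space. In Section~\ref{sect:equiv} we attach to $\X$ a canonical birational orbifold $\Y$, which we call its \emph{McKay model}. For a linear quotient $\X=[V/G]$, with $\X^\circ=[V^\circ/G]$, it is
\[
\Y=\big[\,G_0\text{-}\Hilb(V^\circ)\,/\,(G/G_0)\,\big],\qquad G_0=G\cap \SL(V).
\]
If $\X$ is Gorenstein then $\Y$ is a smooth variety.

\begin{theorem}\label{thm:quant}
Let $\X$ be any orbifold, with McKay model $\Y$. There is a morphism
\[
C^\bullet(\X)[1]\longrightarrow \RG(\Y,T^{poly}_\Y)[1]
\]
in the homotopy category of dg Lie algebras which is bijective on $\HH^i(\X)$ for $i\leq 2$ and injective on $\HH^3(\X)$. It induces an equivalence
\[
\Def(\X)\simeq \Pois(\Y).
\]
\end{theorem}

No crepant resolution of $\X$ is assumed to exist. In the affine case the twisting disappears and the statement becomes elementary.

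\begin{corollary}\label{cor:affine}
Let a finite group $G$ act faithfully on a smooth connected affine variety $X$, and let $\Y$ be the McKay model of $[X/G]$. There is a bijection, natural in the local Artin algebra $R$, between isomorphism classes of
\begin{enumerate}
\item[(i)] flat deformations of the algebra $\O(X)\rtimes G$ over $R$, and
\item[(ii)] flat deformations of $\Y$ over $R$, equipped with an $R$-linear Poisson bracket which vanishes on the closed fiber.
\end{enumerate}
\end{corollary}

For trivial $G$ this is Kontsevich's classification.

\subsection{Crepant resolutions}

The derived McKay conjecture asserts that a Gorenstein orbifold is derived equivalent to every projective crepant resolution of its coarse space. It is known in dimension at most three \cite{BKR,Bri}, and for abelian or symplectic linear groups \cite{Kaw,BK}. We prove its consequence for deformation theory with no restrictions.

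\begin{theorem}\label{thm:mckay}
Let $\X$ be a Gorenstein orbifold of any dimension, and let $Y$ be a projective crepant resolution of its coarse space. Then
\[
\Def(\X)\simeq\Def(Y)\simeq\Pois(Y).
\]
\end{theorem}

\subsection{Formality and symplectic orbifolds}

Negron and Schedler call $\X$ \emph{$\beta$-formal} if the dg algebra $\mathrm{RHom}_{\X^2}(\Delta_\ast\O_\X,\Delta_\ast\O_\X)$ is formal. They observe that this property is derived invariant, whereas formality of the sheaf of algebras is not \cite[\S 8.2]{NS}. The latter fails for every projective symplectic quotient by a non-free action. Nevertheless we have the following.

\begin{theorem}\label{thm:formal}
Every projective orbifold which admits an algebraic symplectic form is $\beta$-formal.
\end{theorem}

So the ring $\HH^\bullet(\X)$, which \cite{NS} conjecturally identifies with orbifold cohomology, determines the Hochschild cochain algebra up to quasi-isomorphism.

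\subsection{Limits of the results}

We do not prove the derived McKay conjecture, nor an isomorphism of the full rings $\HH^\bullet(\X)$ and $\HH^\bullet(Y)$. The comparisons behind Theorems~\ref{thm:quant} and~\ref{thm:mckay} cover exactly the degrees which govern deformations over ordinary, non-derived, bases. Theorem~\ref{thm:formal} concerns the associative structure only, and does not address the affine case asked about in \cite{NS}.

\subsection{References to related literature}

Deformations of $\O(X)\rtimes G$ have been studied for symplectic actions \cite{EG,DE} and for brackets of low polynomial degree \cite{HOT,SW}. Second order obstructions were studied in \cite{HT}. For symplectic linear groups, comparisons with resolutions go back to Ginzburg--Kaledin \cite{GK} and Losev \cite{Los}. The global cup product is investigated in \cite{CH}.

The device of discarding a subset of high codimension is due to Schlessinger \cite{Sch}, and Namikawa used it for Poisson deformations \cite{Nam}. Here we apply it to the Hochschild complex. The point is that codimension four may be discarded, on the orbifold and on its resolutions alike, while the known derived equivalences \cite{BKR,Bri,VdB} reach codimension three. Proposition~\ref{prop:vanishing} is an analog of a vanishing theorem of Kaledin for symplectic resolutions \cite{Kal1}. The passage to $G\cap\SL(V)$ is used in \cite{IU}.

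The proof of Theorem~\ref{thm:formal} follows the twistor method which Kaledin and Lehn introduced for sheaves on K3 surfaces \cite{Kal2,KL}.

\subsection{Organization of the paper}

Section~\ref{sect:ex} contains examples, and Section~\ref{sect:bg} background. In Section~\ref{sect:depth} we show that subsets of codimension four do not affect deformations. Section~\ref{sect:equiv} provides derived equivalences away from such subsets, and Section~\ref{sect:proofs} proves the classification theorems. Theorem~\ref{thm:formal} is proved in Section~\ref{sect:formal}, using a lemma on $A_\infty$-algebras from Appendix~\ref{sect:app}.

\section{Remarks on the McKay model}\label{sect:ex}

\subsection{Examples}

For $G\subset\SL_2$ the McKay model of $[\C^2/G]$ is the minimal resolution. If $G\cap\SL(V)$ is trivial then $\Y=\X^\circ$. For the symmetric group acting on $(\C^2)^m$, the model is the open part of $\Hilb^m(\C^2)$ where the support has at least $m-1$ points.

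Suppose $\X$ is projective and has a crepant resolution $Y$ with $H^1(\O_Y)=H^2(\O_Y)=H^0(\wedge^2T_Y)=0$. A strict Calabi--Yau manifold of dimension at least three is an example. Theorem~\ref{thm:mckay} then says that the noncommutative deformations of $\X$, up to isomorphism, are the ordinary deformations of $Y$.

\subsection{Sharpness}

Take $\X=[\C^4/\pm1]$, which has no crepant resolution. Here $\Y=(\C^4\setminus 0)/\pm 1$. The infinite dimensional space $H^3(\Y,\O_\Y)$ is missed by $\HH^3(\X)$, and the twisted sector in $\HH^4(\X)$ restricts to zero. So the range of degrees in Theorem~\ref{thm:quant} cannot be improved.

\section{Preliminaries}\label{sect:bg}

\subsection{Notations}

Throughout $\X$ has dimension $n$ and coarse space $Z$. \'Etale locally on $Z$, the map $\X\to Z$ is an \'etale base change of $[V/G]\to V/G$, where $G$ is a stabilizer and $V$ the tangent space. For an open set $U\subset Z$ we write $\X_U$ for its preimage.

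A \emph{sector} $W$ is a component of the inertia stack of $\X$. Locally it is a fixed locus $V^g$ modulo the centralizer of $g$. We denote its codimension by $c_W$ and its normal bundle by $N_W$.

\subsection{Hochschild complexes}

We have $\HH^\bullet(\X)=\mathrm{Ext}^\bullet_{\X^2}(\Delta_\ast\O_\X,\Delta_\ast\O_\X)$ \cite[Appendix A]{NS}. The local Ext sheaves are canonically identified in \cite[\S 6]{NS}, following Anno. Hence for each closed $S\subset Z$ there is a spectral sequence
\begin{equation}\label{eq:ss}
E_2^{q,j}=\bigoplus_W H^q_S\big(W,\wedge^{j-c_W}T_W\otimes\det N_W\big)\ \Rightarrow\ \HH^{q+j}_S(\X).
\end{equation}
The subscript denotes supports in the preimage of $S$.

We use Keller's functoriality for Hochschild complexes \cite[\S 5.4]{Kel}. A bimodule which induces a fully faithful functor $\Perf(\fa)\to D(\fb)$ gives a morphism $C^\bullet(\fb)[1]\to C^\bullet(\fa)[1]$ in the homotopy category of dg Lie algebras. This morphism is invertible for a Morita equivalence. Pushforward along an open embedding is fully faithful, so restriction to an open substack is a morphism of dg Lie algebras in this sense.

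\subsection{Maurer--Cartan spaces}

Let $\MC(\fg)(R)$ denote Hinich's Kan complex of Maurer--Cartan elements of $\fg\otimes\mathfrak{m}_R$ \cite{Hin}. We consider the following condition on a morphism of dg Lie algebras $C[1]\to C'[1]$:
\begin{equation}\tag{$\ast$}
H^i(C)\to H^i(C')\ \text{ is bijective for $i\leq 2$ and injective for $i=3$.}
\end{equation}

\begin{lemma}\label{lem:MC}
A morphism satisfying $(\ast)$ induces an equivalence of Maurer--Cartan spaces over every local Artin algebra.
\end{lemma}

\begin{proof}
This is standard. For a small extension $R'\to R$ with kernel $I$, the space $\MC(C[1])(R')$ is the homotopy fiber of a natural map from $\MC(C[1])(R)$ to the simplicial vector space with homotopy groups $\pi_i=H^{3-i}(C)\otimes I$. By $(\ast)$, the induced map of these simplicial vector spaces is an equivalence onto a union of components. Now induct on the length of $R$.
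\end{proof}

Taking homotopy limits gives the same conclusion over complete local bases, such as $\C[\![\hbar]\!]$.

\section{Removing subsets of codimension four}\label{sect:depth}

\subsection{Orbifolds}

\begin{proposition}\label{prop:hartogsX}
Let $S\subset Z$ be closed of codimension at least four, with complement $U$. Then the restriction $C^\bullet(\X)\to C^\bullet(\X_U)$ satisfies $(\ast)$.
\end{proposition}

\begin{proof}
The preimage of $S$ in the smooth stack $W$ has codimension at least $4-c_W$. So the $W$-summand in \eqref{eq:ss} vanishes unless $q\geq 4-c_W$ and $j\geq c_W$. Thus $\HH^i_S(\X)=0$ for $i\leq 3$, and $(\ast)$ follows from the long exact sequence for supports.
\end{proof}

\subsection{Crepant resolutions}

Suppose now that $\X$ is Gorenstein and that $\pi:Y\to Z$ is a projective crepant resolution. The preimage of $S$ may be a divisor in $Y$, so the above count does not apply. We use a vanishing theorem instead.

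\begin{proposition}\label{prop:vanishing}
We have $R^q\pi_\ast\Omega^p_Y=0$ whenever $q>p$.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to a linear quotient.}
Let $G\subset \SL(V)$ be finite. Write the eigenvalues of $g\in G$ as $\exp(2\pi i\alpha_k)$ with $0\leq\alpha_k<1$, and let $v_g$ be the monomial valuation with weights $\alpha_k$. The element $g$ is \emph{junior} if $\sum\alpha_k=1$. By \cite{IR}, the crepant exceptional divisors over $V/G$ are given by the $v_g$, as $g$ runs over the junior conjugacy classes. For a positive class function $a$ on the junior elements put
\[
Y(G,a)=\mathrm{Proj}\bigoplus_{m\geq0}\big\{f\in\O(V)^G:\ v_g(f)\geq m\,a(g)\ \text{for all junior } g\big\}.
\]

Consider an \'etale neighborhood $U$ of a point of $Z$ which is also an \'etale neighborhood of the origin in $V/G$. Since $U$ is $\Q$-factorial, there is an effective exceptional divisor $D$ on $Y_U$ with $-D$ relatively ample. Then $Y_U=\mathrm{Proj}\bigoplus_m\pi_\ast\O(-mD)$. Shrink $U$ so that each $g\in G$ has connected fixed locus in $U\times_{V/G}V$. Each junior class then gives exactly one divisor over $U$, and every exceptional divisor of $Y_U$ arises this way.

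Hence $Y_U$ is the pullback of some $Y(G,a)$. The ideals defining $Y(G,a)$ are homogeneous, so it is a $\Gm$-equivariant projective crepant resolution of all of $V/G$. We may therefore assume $Z=V/G$.

\emph{Step 2: the fibers along a stratum.}
Let $H\subset G$ be the stabilizer of a vector, and split $V=V^H\oplus V_H$. Let $V'\subset V$ be the open set of vectors with stabilizer contained in $H$, and put $B=V^H\cap V'$. The finite map $\nu:V^H\to Z$ restricts to an \'etale cover $B\to Z_H$ of a stratum of $Z$.

The quotient $V'/H$ is \'etale over $Z$, and is open in $V^H\times V_H/H$. As in Step 1, the pullback of $Y$ to $V'/H$ is the restriction of some $Y(H,b)$. The valuations $v_g$ with $g\in H$ are invariant under translation by $V^H$. So $Y(H,b)=V^H\times Y_H$ for a $\Gm$-equivariant projective crepant resolution $Y_H$ of $V_H/H$. In particular
\[
Y\times_Z B\cong B\times F_H,
\]
where $F_H$ is the central fiber of $Y_H$.

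The smooth variety $Y_H$ retracts onto the projective variety $F_H$, so $H^k(F_H)$ is pure of weight $k$. By the cohomological McKay correspondence \cite{Bat,DL}, the Hodge--Deligne polynomial of $F_H$ is a polynomial in $uv$. Thus $R^k\pi_\ast\Q$ is locally constant on $Z_H$ and vanishes for odd $k$. For $k=2r$ its pullback to $B$ is a constant variation $\Q(-r)^{\oplus m}$.

\emph{Step 3: the decomposition theorem.}
By Saito \cite{Sai}, the complex of Hodge modules $\pi_\ast\Q_Y$ is a sum of shifts of intersection complexes $\mathrm{IC}(L)$. By Step 2, each $L$ is a summand of some $R^{2r}\pi_\ast\Q|_{Z_H}$. Now $L$ is a summand of $\nu_\ast\nu^\ast L$, finite pushforward preserves intersection complexes, and $V^H$ is smooth. So $\pi_\ast\Q_Y$ is a direct summand of a finite sum of complexes
\[
\nu_\ast\Q_{V^H}(-r)[-2r].
\]
The functor $\mathrm{gr}^F_{-p}\mathrm{DR}$ commutes with proper pushforward, and takes the constant sheaf of a smooth variety to $\Omega^p[-p]$ \cite{Sai}. Hence $R\pi_\ast\Omega_Y^p$ is a summand of a sum of complexes $\nu_\ast\Omega^{p-r}_{V^H}[-r]$. Such a complex lies in degree $r$ and vanishes for $r>p$.
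\end{proof}

\begin{corollary}\label{cor:hartogsY}
Let $S\subset Z$ be closed of codimension at least four, with complement $U$. Then $C^\bullet(Y)\to C^\bullet(Y_U)$ satisfies $(\ast)$.
\end{corollary}

\begin{proof}
Crepancy says that $\pi^!\O_Z=\O_Y$. Grothendieck duality therefore gives
\[
R\pi_\ast\wedge^pT_Y=\mathrm{R}\mathscr{H}om_Z(R\pi_\ast\Omega_Y^p,\O_Z),
\]
and so
\[
\RG_{\pi^{-1}S}(Y,\wedge^pT_Y)=\mathrm{RHom}_Z\big(R\pi_\ast\Omega^p_Y,\ \mathrm{R}\underline{\Gamma}_S\O_Z\big).
\]
The first argument lies in degrees $\leq p$, by Proposition~\ref{prop:vanishing}. The second lies in degrees $\geq 4$, since $Z$ is Cohen--Macaulay. Whence $H^q_{\pi^{-1}S}(Y,\wedge^pT_Y)=0$ for $p+q\leq 3$. Now apply \eqref{eq:ss} to $Y$.
\end{proof}

\section{Derived equivalences in codimension three}\label{sect:equiv}

\subsection{Construction of the McKay model}

For a Gorenstein orbifold $\mathscr{P}$ with coarse space $P$, let $\Hilb(\mathscr{P})$ be the component of the Hilbert scheme which contains the points with trivial stabilizer. It is projective over $P$, and \'etale locally it is a $G$-Hilbert scheme. We use the theorem of Bridgeland--King--Reid \cite{BKR}, in the form given by Chen--Tseng \cite{CT}:
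\begin{quote}
If $\dim \Hilb(\mathscr{P})\times_P\Hilb(\mathscr{P})\leq\dim P+1$, then $\Hilb(\mathscr{P})$ is a crepant resolution of $P$, and the universal substack defines a derived equivalence with $\mathscr{P}$.
\end{quote}
The hypothesis holds if $\mathscr{P}=\mathscr{P}^\circ$. Indeed, a stratum of codimension $c\in\{2,3\}$ has fibers of dimension at most $c-1$, and so contributes at most $\dim P+c-2$ to the dimension of the fiber product.

Now let $\X$ be arbitrary. Take $\mathscr{P}\to\X^\circ$ to be the complement of the zero section in the total space of the canonical bundle. Its stabilizers are the determinant one subgroups of the stabilizers of $\X^\circ$. So $\mathscr{P}$ is Gorenstein and $\mathscr{P}=\mathscr{P}^\circ$. The scaling action of $\Gm$ passes to the Hilbert scheme, and we define
\[
\Y=[\Hilb(\mathscr{P})/\Gm].
\]
This is a smooth stack, projective and birational over $[P/\Gm]$. The latter is a separated Deligne--Mumford stack with the same coarse space as $\X^\circ$. Hence $\Y$ is an orbifold. If $\X$ is Gorenstein then $\Gm$ acts freely on $P$, and $\Y=\Hilb(\X^\circ)$.

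\begin{proposition}\label{prop:model}
There is an equivalence of dg categories $\Perf(\Y)\simeq\Perf(\X^\circ)$. Each stabilizer of $\Y$ acts faithfully on the fiber of the canonical bundle $\omega_\Y$.
\end{proposition}

\begin{proof}
The universal substack is $\Gm$-stable, and so descends to a kernel on $\Y\times_{[P/\Gm]}\X^\circ$. The resulting integral transform and its adjoint commute with base change along the smooth cover $P\to[P/\Gm]$. After this base change the unit and counit are isomorphisms, by the theorem above. So they are isomorphisms.

The differential of the tautological $n$-form on $\mathscr{P}$ is a volume form of weight $\pm1$. By crepancy it induces a volume form of the same weight on $\Hilb(\mathscr{P})$. The stabilizer in $\Gm$ of a point thus acts faithfully on the determinant of the tangent space. It acts trivially along the orbit, which gives the second claim.
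\end{proof}

\subsection{Comparison with a crepant resolution}

We need Van den Bergh's extension \cite[\S 4.4]{VdB} of Bridgeland's theorem \cite{Bri}:
\begin{quote}
Let $Y'\to M$ be a small projective birational morphism of normal quasi-projective varieties, with fibers of dimension at most one. If $M$ has canonical hypersurface singularities of multiplicity at most two, then $Y'$ and its flop have equivalent bounded derived categories of coherent sheaves.
\end{quote}

\begin{proposition}\label{prop:flops}
Let $\X$ be Gorenstein and let $Y\to Z$ be a projective crepant resolution. There is an open $U\subset Z$, with complement of codimension at least four, such that $\Perf(\X_U)\simeq\Perf(Y_U)$ as dg categories.
\end{proposition}

\begin{proof}
We may replace $\X$ by $\X^\circ$. Then $\Y$ and $Y$ are two projective crepant resolutions of $Z$. They coincide if $n\leq2$. In general they are connected by finitely many flops over $Z$ \cite{BCHM},
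\[
\Y=Y_0\dashrightarrow Y_1\dashrightarrow\cdots\dashrightarrow Y_l=Y,\qquad Y_i\to M_i\leftarrow Y_{i+1}.
\]
Each $M_i$ is terminal, and is Gorenstein because it is crepant over $Z$.

The exceptional locus of $Y_i\to M_i$ has dimension at most $n-2$. So the closed set in $M_i$ over which the fibers have dimension at least two has dimension at most $n-4$.

The same bound holds for the closed set where $M_i$ is not a hypersurface of multiplicity at most two. Otherwise this set would meet a general complete intersection threefold in $M_i$. That threefold is Gorenstein and terminal, so its singularities are hypersurface double points \cite{Reid}. At the point of intersection $M_i$ would then have embedding dimension at most $n+1$ and multiplicity at most two, a contradiction.

Let $U$ be the complement of the images in $Z$ of all these closed sets. Over $U$, Van den Bergh's theorem applies to each flop. Together with Proposition~\ref{prop:model}, this gives a triangulated equivalence $D^b(\X_U)\simeq D^b(Y_U)$. The bounded derived category of a quasi-projective scheme has a unique dg enhancement \cite{LO}, so the dg categories are equivalent as well.
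\end{proof}

\section{The classification of deformations}\label{sect:proofs}

\subsection{Formality in the absence of twisted sectors}

\begin{proposition}\label{prop:kontsevich}
Let $\Y$ be an orbifold whose stabilizers act faithfully on the fibers of $\omega_\Y$, for instance a smooth variety. Then the dg Lie algebras $C^\bullet(\Y)[1]$ and $\RG(\Y,T^{poly}_\Y)[1]$ are quasi-isomorphic.
\end{proposition}

\begin{proof}
Let $\D^{poly}$ be the sheaf of polydifferential Hochschild cochains on the \'etale site of $\Y$. Calaque and Van den Bergh prove formality for any locally free Lie algebroid of finite rank on a ringed site \cite{CVdB}. In particular $\D^{poly}[1]$ and $T^{poly}_\Y[1]$ are quasi-isomorphic sheaves of dg Lie algebras. It remains to compare $\RG(\Y,\D^{poly})$ with $C^\bullet(\Y)$.

Every irreducible representation of a stabilizer occurs as the fiber of a power of $\omega_\Y$. So $D_{qc}(\Y)$ is generated by finitely many line bundles $L_0=\O_\Y,L_1,\dots,L_s$, namely suitable powers of $\omega_\Y$ twisted by powers of a very ample bundle on the coarse space. Let $\fa$ be the sheaf of linear categories with these objects, and let $\D_\fa$ be its sheaf of polydifferential Hochschild cochains. The $L_i$ are \'etale locally isomorphic, so restriction to $L_0$ is a quasi-isomorphism of sheaves of dg Lie algebras $\D_\fa[1]\to\D^{poly}[1]$.

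Fix a finite affine cover of the coarse space, and let $\Gamma'$ be the Thom--Sullivan form of the associated \v{C}ech complex. This functor is lax symmetric monoidal, and computes the cohomology of quasi-coherent sheaves. Hence $\fb=\Gamma'(\fa)$ is a dg category Morita equivalent to $\Perf(\Y)$. Evaluation of operators on sections gives a map
\begin{equation}\label{eq:ev}
\Gamma'(\D_\fa)\longrightarrow C^\bullet(\fb,\fb)
\end{equation}
which respects the Gerstenhaber brackets. We claim that it is a quasi-isomorphism.

Let $U$ be an intersection of members of the cover, with embedding $j:\Y_U\to\Y$, and put $\fb_U=\Gamma'(j_\ast j^\ast\fa)$. After taking the \v{C}ech resolution of the coefficients, it suffices to treat the composite
\[
\Gamma'(j_\ast j^\ast\D_\fa)\longrightarrow C^\bullet(\fb_U,\fb_U)\longrightarrow C^\bullet(\fb,\fb_U).
\]
The second map is a quasi-isomorphism because $Rj_\ast$ is fully faithful. Under the quasi-equivalence $\fa(U)\to\fb_U$, the first is identified with
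\[
\D_\fa(U)\longrightarrow C^\bullet(\fa(U),\fa(U)).
\]
Here the source has cohomology $T^{poly}(\Y_U)$ and the target has cohomology $\HH^\bullet(\Y_U)$.

On a twisted sector $W$, the tautological automorphism $g$ acts trivially on $T_W$ and by $\det g\neq1$ on $\det N_W$. So twisted sectors contribute nothing to \eqref{eq:ss}, and $\HH^\bullet(\Y_U)=T^{poly}(\Y_U)$ as well. The resulting endomorphism of $T^{poly}(\Y_U)$ commutes with localization. Over a dense affine open set where $\Y$ is a scheme it is the identity, by the Hochschild--Kostant--Rosenberg theorem. Since $T^{poly}(\Y_U)$ is torsion free, it is the identity everywhere. This proves the claim.
\end{proof}

\subsection{Proofs of the main statements}

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
The complement of $\X^\circ$ has codimension at least four. Consider
\[
C^\bullet(\X)[1]\longrightarrow C^\bullet(\X^\circ)[1]\simeq C^\bullet(\Y)[1]\simeq\RG(\Y,T^{poly}_\Y)[1].
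\]
The first map satisfies $(\ast)$ by Proposition~\ref{prop:hartogsX}. The two equivalences come from Propositions~\ref{prop:model} and~\ref{prop:kontsevich}. Now apply Lemma~\ref{lem:MC}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:affine}]
The algebra $\O(X)\rtimes G$ is Morita equivalent to $\Perf([X/G])$. So the set (i) is $\pi_0\Def([X/G])(R)$, which equals $\pi_0\Pois(\Y)(R)$.

Let $Z^\circ$ be the coarse space of $\X^\circ$. Quotient singularities are rational, so $H^i(\Y,\O)=H^i(Z^\circ,\O)$. This vanishes for $i=1,2$, since $Z$ is affine and Cohen--Macaulay and $Z\setminus Z^\circ$ has codimension at least four. The inclusion
\[
\RG(\Y,\wedge^{\geq1}T_\Y)[1]\longrightarrow\RG(\Y,T^{poly}_\Y)[1]
\]
is therefore bijective on $H^0$ and $H^1$ and injective on $H^2$. Such a map is bijective on gauge classes of Maurer--Cartan elements \cite{Man}. By descent \cite{Hin}, the gauge classes for the smaller Lie algebra form the set (ii).
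\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mckay}]
With $U$ as in Proposition~\ref{prop:flops} we have morphisms of dg Lie algebras
\[
C^\bullet(\X)[1]\longrightarrow C^\bullet(\X_U)[1]\simeq C^\bullet(Y_U)[1]\longleftarrow C^\bullet(Y)[1].
\]
The outer maps satisfy $(\ast)$, by Proposition~\ref{prop:hartogsX} and Corollary~\ref{cor:hartogsY}. So $\Def(\X)\simeq\Def(Y)$ by Lemma~\ref{lem:MC}. Finally, $\Def(Y)\simeq\Pois(Y)$ by Proposition~\ref{prop:kontsevich}.
\end{proof}

\section{Formality for projective symplectic orbifolds}\label{sect:formal}

In this section $\X$ is projective, with symplectic form $\sigma$. By GAGA we may compute its Hochschild cochain algebra analytically.

\subsection{The twistor family}

The orbifold $\X$ has a Ricci-flat K\"ahler metric $h$ \cite[\S 6.5]{Joy}, for which $\sigma$ is parallel by Bochner's formula. Let $I$ be the complex structure and write $\mathrm{Re}\,\sigma=h(A-,-)$. Then $J=A(-A^2)^{-1/2}$ is a parallel orthogonal complex structure which anticommutes with $I$. So $\X$ is hyperk\"ahler.

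Let $f:\T\to\PP^1$ be the twistor family \cite{HKLR}. Its fiber at $0$ is $\X$, and its fiber at $\infty$ is the complex conjugate of $\X$. It carries a relative symplectic form with values in $\O(2)$.

Stabilizers preserve the hyperk\"ahler structure. So each sector $W$ is a compact hyperk\"ahler orbifold, possibly with generic stabilizer, and the sectors of $\T$ are the twistor families $f_W:\T_W\to\PP^1$. Write $T_W$, $\Omega_W$ and $N_W$ also for the relative tangent, relative cotangent and normal bundles of $\T_W$. The relative symplectic form gives
\begin{equation}\label{eq:twist}
\wedge^pT_W\cong\Omega^p_W\otimes f_W^\ast\O(2p),\qquad \det N_W\cong f_W^\ast\O(c_W).
\end{equation}
Call a bundle on $\PP^1$ \emph{pure of weight $k$} if it is a sum of copies of $\O(k)$.

\begin{lemma}\label{lem:weights}
The sheaf $R^qf_{W\ast}(\wedge^pT_W\otimes\det N_W)$ is a pure bundle of weight $p+q+c_W$. Its formation commutes with restriction to fibers.
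\end{lemma}

\begin{proof}
The fibers of $f_W$ are compact K\"ahler. So $R^qf_{W\ast}\Omega^p_W$ commutes with base change, and is the graded piece $F^p/F^{p+1}$ of the Hodge filtration on $H^{p+q}(W,\C)\otimes\O_{\PP^1}$.

The group $\mathrm{SU}(2)$ of unit quaternions acts on harmonic forms, and permutes the Hodge filtrations of the fibers. The holomorphic subbundles $F^p$ are thus invariant under $\mathrm{SU}(2)$, and hence under $\SL_2(\C)$. The maximal torus fixing $0\in\PP^1$ acts on $H^{p,q}(W)$ with the single weight $p-q$. The unipotent radical of the stabilizer of $0$ must then act trivially on this fiber.

So $F^p/F^{p+1}$ is pure of weight $\pm(p-q)$, with a universal sign. The relative symplectic form spans a copy of $\O(-2)$ in $F^2H^2$, so the weight is $q-p$. Now use \eqref{eq:twist}.
\end{proof}

\subsection{Purity of Hochschild cohomology}

Let $F:\T\times_{\PP^1}\T\to\PP^1$ be the projection, and put
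\[
\mathscr{H}^k=R^kF_\ast\,\mathrm{R}\mathscr{E}nd(\Delta_\ast\O_\T).
\]

\begin{proposition}\label{prop:pure}
The sheaf $\mathscr{H}^k$ is a pure bundle of weight $k$, and restriction identifies its fiber at $0$ with $\HH^k(\X)$.
\end{proposition}

\begin{proof}
Locally $\T$ is the product of a disc with a chart $[V/G]$. There $\Delta_\ast\O_\T$ is the sum of the structure sheaves of the graphs of the elements $g\in G$. Each graph meets the diagonal cleanly, and the excess bundle is the relative tangent bundle of the fixed locus. The formula for Ext sheaves of a clean intersection \cite[Appendix A]{CKS} therefore gives the relative form of \eqref{eq:ss},
\[
E_2^{q,j}=\bigoplus_WR^qf_{W\ast}\big(\wedge^{j-c_W}T_W\otimes\det N_W\big)\ \Rightarrow\ \mathscr{H}^{q+j}.
\]
By Lemma~\ref{lem:weights}, $E_2^{q,j}$ is pure of weight $q+j$.

This spectral sequence maps to that of each fiber, and on $E_2$ the map is evaluation at the corresponding point. For the fiber $\X$ the spectral sequence degenerates, by the orbifold Hochschild--Kostant--Rosenberg theorem (\cite{ACH} for global quotients, \cite{FPSS} in general). By conjugation it also degenerates at $\infty$.

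Suppose inductively that $E_r=E_2$. Then $d_r$ is a map from a pure bundle of weight $k$ to one of weight $k+1$, that is, a matrix of sections of $\O(1)$. It vanishes at both $0$ and $\infty$, so it is zero. Thus the spectral sequence degenerates. An extension of pure bundles of weight $k$ is pure of weight $k$, and the claim about the fiber at $0$ follows by comparing associated graded pieces.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formal}]
Write $\mathscr{H}^k=H^k\otimes\O(k)$ and $H=\bigoplus_kH^k$. The product $\mathscr{H}^k\otimes\mathscr{H}^l\to\mathscr{H}^{k+l}$ is a section of a trivial bundle. So it comes from a constant product $m$ on $H$.

Cover $\PP^1$ by the two affine lines with coordinates $t$ and $t^{-1}$. Let $R_0$, $R_\infty$ and $R$ be the rings of holomorphic functions on these lines and on their intersection. Take endomorphisms of an injective resolution of $\Delta_\ast\O_\T$ over the preimages of these three sets. This gives dg algebras and restriction maps
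\[
K_0\longrightarrow K\longleftarrow K_\infty,
\]
linear over $R_0$, $R$ and $R_\infty$ respectively. The three sets are Stein, so the cohomology algebras are $H\otimes R_0$, $H\otimes R$ and $H\otimes R_\infty$.

These modules are free, so minimal $A_\infty$-models exist and are unique up to isotopy \cite{Kad,Lun}. Here an isotopy is an $A_\infty$-isomorphism with identity linear part. Let $(m_k)$ and $(m'_k)$ be minimal models of $K_0$ and $K_\infty$. After extending scalars to $R$, both are minimal models of $K$.

The two trivializations of $\mathscr{H}^l$ differ by $t^l$, and $m'_k$ has degree $2-k$. So $(m_k)$ is isotopic over $R$ to $(t^{2-k}m'_k)$. By Lemma~\ref{lem:liouville}, there is an $A_\infty$-quasi-isomorphism $(H\otimes R_0,m)\to K_0$ inducing the identity on cohomology. Restriction to the fiber at $0$ now gives a composite
\[
(H,m)\longrightarrow(H\otimes R_0,m)\longrightarrow K_0\longrightarrow\mathrm{RHom}_{\X^2}(\Delta_\ast\O_\X,\Delta_\ast\O_\X),
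\]
which is a quasi-isomorphism by Proposition~\ref{prop:pure}.
\end{proof}

\appendix

\section{Families of minimal $A_\infty$-algebras}\label{sect:app}

The following is a form of Kaledin's criterion \cite{Kal2}; see also \cite{Lun}. We include a direct proof. The rings $R_0$, $R_\infty$ and $R$ are as above.

\begin{lemma}\label{lem:liouville}
Let $(H,m)$ be a finite dimensional graded algebra. Let $(m_k)$ and $(m'_k)$ be minimal $A_\infty$-structures on $H\otimes R_0$ and $H\otimes R_\infty$ with $m_2=m'_2=m$. If $(m_k)$ is isotopic over $R$ to $(t^{2-k}m'_k)$, then $(m_k)$ is isotopic over $R_0$ to the structure with no higher products.
\end{lemma}

\begin{proof}
Give a multilinear map on $H$ weight $j$ if it lowers degree by $j$. The Gerstenhaber bracket is additive on weights. We write the two structures as
\[
m+\sum_{j\geq1}\mu_j\qquad\text{and}\qquad m+\sum_{j\geq1}\mu'_j,
\]
where $\mu_j=m_{j+2}$ and $\mu'_j=m'_{j+2}$. An isotopy acts as $\exp(\mathrm{ad}\,\eta)$, with $\eta=\sum_{j\geq1}\eta_j$ and $\eta_j$ of weight $j$ and arity $j+1$. Multiplication by $t^{-j}$ in weight $j$ respects the bracket. So the hypothesis is preserved if we change either structure by an isotopy over its own ring.

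Suppose that $\mu_i=\mu_i'=0$ for $i<j$, and choose $\eta$ over $R$ with
\[
\exp(\mathrm{ad}\,\eta)\Big(m+\sum_i\mu_i\Big)=m+\sum_it^{-i}\mu'_i.
\]
Comparing weights below $j$ shows successively that $[\eta_i,m]=0$ for $i<j$. In weight $j$ the equation then reads
\[
\mu_j+[\eta_j,m]=t^{-j}\mu'_j.
\]
Let $Q$ be the space of maps on $H$ of weight $j$ and arity $j+2$, modulo the image of $[-,m]$. It is finite dimensional. The class of $\mu_j$ is an entire function of $t$ with values in $Q$, and by the last equation it tends to zero at infinity. By Liouville's theorem the classes of $\mu_j$ and $\mu'_j$ both vanish.

We may therefore remove $\mu_j$ and $\mu_j'$ by isotopies of weight $j$ over $R_0$ and $R_\infty$. As $j$ increases, the composites of these isotopies stabilize in each arity. Their limit is the required isotopy.
\end{proof}

\end{document}
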